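# Volatility matrix estimators for discretely sampled semimartingales in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate, in operator norm, the integrated volatility matrix of an Itô semimartingale of dimension $n^\delta$ from $n$ observations, when every projection has jump activity at most $r$. The jump-free rate is attainable for $r<1+\delta$, and in polynomial time for $r<2/(2-\delta)$. Beyond the second threshold we give polynomial-time estimators whose exponent matches lower bounds in two standard restricted models of computation.

*AMS subject classifications.* Primary 62M05, 62C20; secondary 62H12, 60G51, 68Q17.

*Key words.* Jumps, discrete sampling, minimax rates, high dimension, computational barriers.

## 1. Introduction.

Aït-Sahalia and Jacod [1] asked when volatility can be estimated as accurately in the presence of jumps as in their absence. For a real process observed $n$ times on $[0,1]$, the answer depends on the activity $r$ of the jumps. Jacod and Reiss [10] proved that the rate $n^{-1/2}$ is lost as soon as $r>1$, and that the minimax error for Lévy processes is then $(n\log n)^{-(1-r/2)}$. Liu [13] showed that the logarithmic gain disappears for general semimartingales. Crossing the barrier $r=1$ has required a specific structure, such as the stable-like jumps of [11].

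One motivation in [1] is to manage diffusive risk and jump risk separately. For a portfolio of $d$ assets this calls for the whole matrix
$$C=\int_0^1c_t\,dt ,$$
where $c_t$ is the spot covariance of the continuous part. The operator norm is the natural loss, since it controls the error on all portfolios at once. We take $d\approx n^\delta$ with $0<\delta<1$, and we assume only that each portfolio of unit norm satisfies the hypothesis of [10].

Without jumps the optimal error is $\sqrt{d/n}$. We find that the barrier $r=1$ moves, and splits into
$$r_c=\frac2{2-\delta}\quad<\quad r_s=1+\delta .$$
The table gives the exponent $a$ of the error $n^{-a}$. The number $\gamma$ is explicit; see (5.2).

| jump activity | minimax exponent | polynomial-time exponent |
|---|---|---|
| $r\le r_c$ | $(1-\delta)/2$ | $(1-\delta)/2$ |
| $r_c<r\le r_s$ | $(1-\delta)/2$ | $\gamma<(1-\delta)/2$ |
| $r_s<r<2$ | $1-r/2$ | $\gamma<1-r/2$ |

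For $r<r_c$, one polynomial-time estimator, which uses no knowledge of $r$, is asymptotically equivalent to the realized covariance of the unobserved continuous part. The upper bounds require no regularity of the volatility or of the jump compensator. Both thresholds already occur for Lévy processes.

The optimality of the last column is proved for two classes of procedures: sums of arbitrary functions of a small polynomial number of increments, and procedures based on subexponentially many estimating equations. These are the usual forms of evidence for computational hardness [5, 8]. We do not prove a lower bound for all polynomial-time algorithms.

Minimax rates for covariances with jumps are known in fixed dimension [17]. Belomestny and Trabs [4] treat low-rank matrices in high dimension, with optimality for fixed $d$. Large volatility matrices of continuous processes are studied in [20, 22]. Koike [12] bounds the norm of realized covariances with jumps, without separating the two components. We know of no earlier determination of either threshold.

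The main step is to show that infinite variation jumps split into a limited number of outliers and a remainder which is small in all directions simultaneously. The splitting is inspired by Maurey's factorization theorem [16]; see [19] for related perturbation models in robust statistics. We then remove outliers with the sparse singular value certificates of Diakonikolas, Hopkins, Pensia and Tiegel [6]. The lower bounds adapt the hidden direction construction of [7, 15].

Section 2 describes the model. Section 3 introduces a family of estimators and bounds their error. Sections 4 and 5 treat unrestricted and polynomial-time estimation, and Section 6 contains the computational lower bounds. Section 7 works out the case $d\ge\sqrt n$.

## 2. The setting.

Fix $\delta\in(0,1)$, $r\in[1,2)$ and $A>0$, and put $d=\lfloor n^\delta\rfloor$. Let $X$ be an $\mathbb R^d$-valued Itô semimartingale with continuous martingale part $X^c$. For a unit vector $u$, write $(b^u_t,u^\top c_tu,F^u_t)$ for the spot characteristics of $u\cdot X$, with truncation function $x1_{\{|x|\le1\}}$. The class $\mathcal S$ consists of all $X$ such that
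$$|b_t^u|+u^\top c_tu+\int(|x|^r\wedge1)\,F^u_t(dx)\le A\qquad\text{for all }t\in[0,1],\ \|u\|=1. \tag{2.1}$$
Its subclass of Lévy processes is $\mathcal L$. Activities below $1$ are covered by $r=1$.

Condition (2.1) allows jumps in any number of unknown directions. Rotation invariant stable processes of index $\alpha<r$ satisfy it with $A$ independent of $d$. It does limit idiosyncratic jumps: $d$ independent standard $\alpha$-stable coordinates would need $A$ of order $d^{1-\alpha/2}$.

We observe $x_i=\sqrt n\,(X_{i/n}-X_{(i-1)/n})$ for $1\le i\le n$. Write $x_i=g_i+y_i$, where $g_i$ is the rescaled increment of $X^c$. The benchmark is the infeasible estimator $\widetilde C=\frac1n\sum_i g_ig_i^\top$. With $\|\cdot\|$ the operator norm, we set
$$\mathcal R(\widehat C,\mathcal T)=\sup_{X\in\mathcal T}\big(\mathbb E\|\widehat C-C\|^2\big)^{1/2},\qquad \mathcal D(\widehat C)=\sup_{X\in\mathcal S}\big(\mathbb E\|\widehat C-\widetilde C\|^2\big)^{1/2}.$$

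Throughout, $n$ is large and $\ell=\log n$. The letter $K$ denotes a constant depending only on fixed parameters, and $a\lessapprox b$ means $a\le K\ell^Kb$. An event is *overwhelming* if its complement has probability $O(n^{-a})$ for every $a$, uniformly over $\mathcal S$. We write $\mathbb E_i$ and $\mathbb P_i$ for conditioning on the past at time $(i-1)/n$. The $n\times d$ matrix with rows $g_i$ is $G$, and $G_J$ keeps the rows in $J$. Finally, $\Gamma$ is an $n\times d$ matrix of independent $N(0,1)$ variables.

The exponential martingale inequality and a $1/2$-net of the sphere give
$$\mathbb P_i(|u\cdot g_i|>t)\le2e^{-t^2/2A},\qquad \mathbb P_i(\|g_i\|>t)\le2\cdot5^de^{-t^2/8A}. \tag{2.2}$$
Hence $n\,u^\top(\widetilde C-C)u$ is a sum of conditionally subexponential martingale differences. By Bernstein's inequality on a $1/4$-net, $\|\widetilde C-C\|$ exceeds $K(\sqrt{(d+t)/n}+(d+t)/n)$ with probability at most $2e^{-t}$. Therefore
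$$\mathcal R(\widehat C,\mathcal S)\le K\sqrt{d/n}+\mathcal D(\widehat C). \tag{2.3}$$

## 3. About trimmed realized covariances.

All our estimators discard a set of increments, chosen so that no $m$ of the remaining ones carry much variance in a common direction.

For an integer $m\le n$, let
$$\mathcal V=\Big\{(w,u):\ w\in\{0,1\}^n,\ \textstyle\sum_i w_i=m,\ u\in\mathbb R^d,\ \|u\|=1\Big\}.$$
Let $q\ge6$ be even. A *pseudo-expectation of degree $q$* is a linear functional $\widetilde E$ on the polynomial functions of degree at most $q$ on $\mathcal V$, such that $\widetilde E1=1$ and $\widetilde EP^2\ge0$ whenever $\deg P\le q/2$. For $q=\infty$ we use true expectations on $\mathcal V$. For a matrix $\mathbf a$ with rows $a_1,\dots,a_n$, define
$$N_{m,q}(\mathbf a)^2=\max_{\widetilde E}\ \sum_{i=1}^n\widetilde E\big[w_i(a_i\cdot u)^2\big].$$
Each summand is a nonnegative quadratic form in $a_i$. So $N_{m,q}$ is a seminorm, and it does not increase when rows are multiplied by numbers in $[0,1]$. Considering Dirac masses, and using $1-w_i=(1-w_i)^2$, we get
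$$\max_{|J|\le m}\|\mathbf a_J\|=N_{m,\infty}(\mathbf a)\le N_{m,q}(\mathbf a)\le\|\mathbf a\|. \tag{3.1}$$

Put $\bar x_i=x_i1_{\{\|x_i\|\le\ell\sqrt d\}}$. Let $\widehat\omega$ minimize, up to an additive error $1$, the convex function
$$\omega\mapsto N_{m,q}\big((\sqrt{\omega_i}\,\bar x_i)_{i\le n}\big)^2\quad\text{on}\quad\Big\{\omega\in[0,1]^n:\ \sum_i(1-\omega_i)\le m\Big\}. \tag{3.2}$$
The estimator is
$$\widehat C_{m,q}=\frac1n\sum_{i=1}^n\bar x_i\bar x_i^\top\,1_{\{\widehat\omega_i\ge1/2\}}.$$
For fixed finite $q$, the values and subgradients of (3.2) are given by a semidefinite program of size $n^{O(q)}$. Its feasible set is compact, and the uniform law on $\mathcal V$ is strictly feasible. Thus $\widehat C_{m,q}$ is computable in polynomial time.

The next result reduces the whole semimartingale problem to one Gaussian quantity, $\nu_{m,q}=\mathbb EN_{m,q}(\Gamma)$.

**Theorem 1.** *If $n^{1/4}\le m\le n^{r/2}$, then for every $q$,*
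$$\mathcal D(\widehat C_{m,q})\lessapprox\frac{d+\nu_{m,q}^2}{n}+m^{1-2/r}.$$

The proof uses three lemmas. The first is a convex comparison in the spirit of Hajek [9].

**Lemma 1.** *Let $N$ be a seminorm on $n\times d$ matrices with $N\le\|\cdot\|$. Then $N(G)\le K(\mathbb EN(\Gamma)+\ell)$ with overwhelming probability.*

*Proof.* Take an independent Brownian motion $W'$, and let $G'$ be the matrix of rescaled increments of $\int(AI-c_t)^{1/2}dW'_t$. By Lévy's characterization, $G+G'$ has the law of $\sqrt A\,\Gamma$. Also $G'$ is centered given the original probability space. Jensen's inequality and Gaussian concentration yield
$$\|N(G)\|_{L^a}\le\sqrt A\,\big(\mathbb EN(\Gamma)+K\sqrt a\big)\qquad(a\ge1).$$
Apply Markov's inequality with $a=\ell^2$. ∎

We have $\mathbb E\|\Gamma_J\|\le\sqrt d+\sqrt{|J|}$. Gaussian concentration and a union bound over $J$ then give
$$\nu_{j,\infty}^2\le K(d+j\ell). \tag{3.3}$$

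The second lemma finds a single ellipsoid which separates large from small values in all directions. Let $\mathcal M$ be the set of nonnegative definite matrices of trace $1$.

**Lemma 2.** *Let $y$ be a random vector with $\mathbb E[1\wedge(v\cdot y)^2]\le\varepsilon$ for all unit $v$.*

*a) For every $M\in\mathcal M$, we have $\mathbb P(y^\top My>1)\le11\varepsilon$.*

*b) For some $M\in\mathcal M$, we have $\big\|\mathbb E[yy^\top1_{\{y^\top My\le1\}}]\big\|\le14\varepsilon$.*

*Proof.* Put $\Phi(M)=\mathbb E[1-e^{-y^\top My/2}]$. If $\xi\sim N(0,M)$ is independent of $y$, then
$$\Phi(M)=\mathbb E[1-\cos(\xi\cdot y)]\le2\,\mathbb E[1\wedge(\xi\cdot y)^2]\le2\varepsilon\,\mathbb E[1+\|\xi\|^2]=4\varepsilon .$$
This gives (a).

Now let $M$ maximize the continuous function $\Phi$ on $\mathcal M$. The derivative of $\Phi((1-t)M+tvv^\top)$ at $t=0+$ is nonpositive. The integrand is bounded and concave in $t$, so monotone convergence lets us differentiate under the expectation. We obtain
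$$\mathbb E\big[(v\cdot y)^2e^{-y^\top My/2}\big]\le\mathbb E\big[y^\top My\,e^{-y^\top My/2}\big]\le2\Phi(M)\le8\varepsilon,$$
where we used $se^{-s}\le1-e^{-s}$. This gives (b). ∎

For $1\le L\le\sqrt n$, set
$$\varepsilon(L)=n^{r/2-1}L^{-r}. \tag{3.4}$$

**Lemma 3.** *For each unit $v$ we can write $v\cdot y_i=\beta+\mu+\zeta$, where, with $\varepsilon=\varepsilon(L)$,*
$$|\beta|\le2AL\varepsilon,\qquad\mathbb E_i\mu^2\le AL^2\varepsilon,\qquad\mathbb E_i[\mu g_i]=0,\qquad\mathbb P_i(\zeta\ne0)\le A\varepsilon .$$
*In particular, $\mathbb E_i[1\wedge(v\cdot y_i/L)^2]\le K\varepsilon$.*

*Proof.* Use the canonical decomposition of $v\cdot X$ with truncation level $h=L/\sqrt n$. By (2.1), the drift is at most $2Ah^{1-r}$ in absolute value. The compensated small jumps have spot variance at most $Ah^{2-r}$, and they are orthogonal to $X^c$. The large jumps have intensity at most $Ah^{-r}$. Integrate over the $i$th interval and multiply by $\sqrt n$. ∎

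*Proof of Theorem 1.*

1) *Splitting the jumps.* Choose $L$ so that $\varepsilon=\varepsilon(L)=m/(K_0n)$, with $K_0\ge1$ a large constant. Then $1\le L\le\sqrt n$. Put $\theta=\varepsilon L^2=(m/K_0)^{1-2/r}$. Each of $\varepsilon$, $L\varepsilon$ and $\varepsilon(1)$ is at most $\theta$.

Apply Lemma 2(b) to the conditional law of $y_i/L$. By the measurable maximum theorem, the resulting matrix $M_i$ can be chosen measurable with respect to the past. Define
$$B=\{i:y_i^\top M_iy_i>L^2\},\qquad B'=\{i:\|y_i\|^2>d\},\qquad z_i=y_i1_{\{i\notin B,\ \|y_i\|\le2\ell\sqrt d\}}.$$
If $K_0$ is large enough, Lemmas 2 and 3 give
$$\mathbb P_i(i\in B)\le\frac m{2n},\qquad\mathbb P_i(i\in B')\le K\theta,\qquad\|\mathbb E_iz_iz_i^\top\|\le K\theta. \tag{3.5}$$
For the second bound they are used with $L=1$ and $M=I/d$. By Bernstein's inequality and (2.2), the following event is overwhelming:
$$|B|\le m,\qquad|B'|\le Kn\theta,\qquad\max_i\|g_i\|\le\ell\sqrt d/2. \tag{3.6}$$

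2) *The cross moment.* We claim that $\|\mathbb E_ig_iz_i^\top\|\lessapprox\theta$. Fix unit vectors $u,v$, and decompose $v\cdot y_i$ as in Lemma 3. Let $\mathcal E$ be the event that $i\in B\cup B'$ or $\zeta\neq0$. Then $\mathbb P_i(\mathcal E)\le K\theta$, and
$$v\cdot z_i=\beta+\mu+(v\cdot z_i-\beta-\mu)1_{\mathcal E}.$$
Multiply by $u\cdot g_i$ and take the conditional expectation. The first term is at most $K\theta$ in absolute value, and the second vanishes. By Cauchy–Schwarz, the third is at most $K\sqrt\theta\,(\mathbb E_i[(u\cdot g_i)^21_{\mathcal E}])^{1/2}$. Splitting according to whether $|u\cdot g_i|\le\ell$ and using (2.2), we get $\mathbb E_i[(u\cdot g_i)^21_{\mathcal E}]\lessapprox\theta$. This proves the claim.

3) *Concentration.* We use the matrix Freedman inequality [21]. Let $D_i$ be $d\times d$ martingale differences with $\|D_i\|\le R$, and suppose that $\sum\mathbb E_iD_iD_i^\top$ and $\sum\mathbb E_iD_i^\top D_i$ have norm at most $\sigma^2$. Then
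$$\mathbb P\Big(\Big\|\sum D_i\Big\|>t\Big)\le2d\exp\Big(-\frac{t^2}{2\sigma^2+2Rt/3}\Big).$$
Apply this to the centered versions of $z_iz_i^\top$ and $g_iz_i^\top1_{\{\|g_i\|\le\ell\sqrt d\}}$. By (2.2), the indicator changes the conditional means by less than any power of $1/n$.

In both cases $R\lessapprox d$ and $\sigma^2\lessapprox nd\theta$. This follows from (3.5) and from
$$\mathbb E_i[\|z_i\|^2(u\cdot g_i)^2]\le\ell^2\,\mathbb E_i\|z_i\|^2+4\ell^2d\,\mathbb E_i[(u\cdot g_i)^21_{\{|u\cdot g_i|>\ell\}}]\lessapprox d\theta .$$
Let $Z$ have rows $z_i$. With overwhelming probability,
$$\|Z\|^2+\|G^\top Z\|\lessapprox d+n\theta. \tag{3.7}$$

4) *The trimming.* Work on (3.6) and (3.7). For $i\notin B$, either $\bar x_i=0$ or $\bar x_i=g_i+z_i$. The weights $\omega_i=1_{\{i\notin B\}}$ are feasible in (3.2), so the value at $\widehat\omega$ is at most
$$T=(N_{m,q}(G)+\|Z\|)^2+1 .$$
Let $H$ be the set of $i$ with $\widehat\omega_i\ge1/2$ and $\|x_i\|\le\ell\sqrt d$, and let $J$ be the complement of $H\setminus B$. Then
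$$n(\widehat C_{m,q}-\widetilde C)=\sum_{i\in H\cap B}x_ix_i^\top-\sum_{i\in J}(g_i+z_i)(g_i+z_i)^\top+G^\top Z+Z^\top G+Z^\top Z .$$
Since $|B|\le m$, the first sum has norm at most $2T$ by (3.1). The second has norm at most $2\|G_J\|^2+2\|Z\|^2$.

At most $2m$ weights are below $1/2$, and $\|x_i\|>\ell\sqrt d$ implies $i\in B'$. Hence $|J|\le3m+|B'|\le Kn\theta$. Lemma 1, (3.3) and (3.7) now bound the whole expression by $K\ell^K(d+\nu_{m,q}^2+n\theta)$ with overwhelming probability.

The exceptional event is negligible in $L^2$, because $\|\widehat C_{m,q}\|\le\ell^2d$ and $\|\widetilde C\|$ has bounded moments. ∎

## 4. Estimation of $C$ with unrestricted computation.

**Theorem 2.** *a) For some $c>0$, every estimator satisfies*
$$\mathcal R(\widehat C,\mathcal L)\ge c\,\big(\sqrt{d/n}+(n\log n)^{-(1-r/2)}\big).$$
*b) With $m=\lfloor n^{r/2}\rfloor$, we have $\mathcal D(\widehat C_{m,\infty})\lessapprox d/n+n^{-(1-r/2)}$.*

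*Thus the minimax exponent over both $\mathcal L$ and $\mathcal S$ is $\min\{(1-\delta)/2,\,1-r/2\}$. If $r<1+\delta$, then $\mathcal D(\widehat C_{m,\infty})=o(\sqrt{d/n})$.*

*Proof.* Part (b) follows from Theorem 1 and (3.3).

The first term in (a) is the classical Gaussian bound. It follows from Fano's lemma for the covariances $\frac A2(I+c\sqrt{d/n}\,vv^\top)$, with $v$ in a packing of the sphere of exponential size.

For the second term, only $r>1$ matters. Theorem 3.1 of [10] and its proof provide two symmetric real Lévy processes satisfying (2.1). Their volatilities differ by a multiple of $(n\log n)^{-(1-r/2)}$, and the total variation distance between their sampled laws tends to $0$. Place them in the first coordinate. ∎

## 5. Estimation of $C$ in polynomial time.

### 5.1. The rates.

Let $k_0=\lfloor1/\delta\rfloor$, and define
$$\lambda_k=\frac{\max(k\delta,1)+1-r}{4k-2r},\qquad\lambda=\min(\lambda_{k_0},\lambda_{k_0+1}), \tag{5.1}$$
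$$\gamma=\min\Big\{\frac{1-\delta}2,\ (2-r)\Big(\frac12-\lambda\Big)\Big\}. \tag{5.2}$$
Let $\lambda'_k$ be defined as $\lambda_k$, with $k\delta$ in place of $\max(k\delta,1)$. Then $\lambda_k\ge\lambda'_k$, with equality for $k=k_0+1$. A direct computation gives
$$\lambda'_k=\frac\delta4-\frac{(2-\delta)(r-r_c)}{4(2k-r)},\qquad(2-r)\Big(\frac12-\lambda_k'\Big)=\frac{1-\delta}2-\frac{(k-1)(2-\delta)(r-r_c)}{2(2k-r)}. \tag{5.3}$$
Hence $\gamma=(1-\delta)/2$ when $r\le r_c$. When $r>r_c$ we have $0<\lambda<\delta/4$. Since $\lambda_1=1/2$, the minimum in (5.1) is then attained at some $k\ge2$, and $\gamma<\min\{(1-\delta)/2,\,1-r/2\}$.

**Theorem 3.** *a) Let $m=\lfloor\sqrt n\,e^{-\sqrt{\log n}}\rfloor$. If $r<r_c$, then $\mathcal D(\widehat C_{m,6})=o(\sqrt{d/n})$.*

*b) For every $r\in[1,2)$ and $\eta>0$ there are a finite $q$ and a sequence $m=m_n$ such that $\mathcal R(\widehat C_{m,q},\mathcal S)\le n^{-\gamma+\eta}$ for large $n$.*

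**Remark 1.** The estimator in (a) depends on neither $r$ nor $A$. Any limit theorem for $\sqrt{n/d}\,(\widetilde C-C)$ which is stable under perturbations of vanishing operator norm also holds for it.

**Remark 2.** Here is the intuition for $r_c$. Two rescaled increments with jumps of size $L$ in the same direction have a scalar product of order $L^2$. This stands out from the Gaussian fluctuation $\sqrt d$ only if $L>d^{1/4}$. Smaller jumps can add $n^{r/2-1}d^{(2-r)/4}$ to the variance in that direction, and this is below $\sqrt{d/n}$ exactly when $r<r_c$.

### 5.2. Some preliminaries.

We need upper bounds on $\nu_{m,q}$. Part (a) below is the usual coherence bound. The case $k=2$ of (b) is the bound of [6], whose use of Schatten norms we follow. Since we need all $k$, we include a proof. Its treatment of repeated indices is in the spirit of Pisier [18].

**Lemma 4.** *a) We have $\nu_{m,6}^2\lessapprox d+m\sqrt d$.*

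*b) Let $k\ge2$ satisfy $(k-1)\delta\le1$, let $\sqrt n\le m\le n$, and put $\mathcal B=n+\sqrt{nd^k}$. For each even $p\ge2$ there is $q=q(k,p)$ such that*
$$\nu_{m,q}^2\lessapprox d^{k/p}\,m^{1-1/k}\mathcal B^{1/k}.$$

Write $P\le_sQ$ when $Q-P$ agrees on $\mathcal V$ with a sum of squares of polynomials. In (b), all degrees are bounded in terms of $k$ and $p$, and $q$ is taken above that bound. Then $P\le_sQ$ implies $\widetilde EP\le\widetilde EQ$.

We use the following facts freely. Products of sums of squares are sums of squares. So are $w_i$, $1-w_i$, nonnegative polynomials in one variable, and nonnegative forms in two variables. In particular, $0\le_sP\le_sQ$ implies $P^j\le_sQ^j$.

For a symmetric matrix $P$ with polynomial entries and an even $p$, put $\tau(P)=\widetilde E\operatorname{tr}P$ and $|P|_p=\tau(P^p)^{1/p}$. We use the notation $\tau$ for products of such matrices as well.

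**Lemma 5.** *For such matrices, $|\tau(P_1\cdots P_p)|\le\prod_s|P_s|_p$.*

*Proof.* By scaling we may assume that all $|P_s|_p\le1$. Let $f$ be the maximum of $|\tau|$ over words of length $p$ in the $P_s$, and suppose $f>0$. Among maximizing words, take one with the longest cyclic run of a single letter, of length $j$.

Rotate the word and cut it into halves $UV$, so that $U$ ends with $\min(j,p/2)$ letters of this run. Cauchy–Schwarz gives $f^2\le\tau(UU^\top)\tau(V^\top V)$. Hence $UU^\top$ is also a maximizing word, and it has a run of length at least $\min(2j,p)$. So $j=p$, and $f\le1$. ∎

We also use the iterated noncommutative Khintchine inequality [2, Theorem 2.4]. Let
$$Y=\sum\xi^{(1)}_{e_1}\cdots\xi^{(J)}_{e_J}\,A_{e_1\dots e_J},$$
where the $\xi^{(j)}$ are independent standard Gaussian vectors, the $A_{e_1\dots e_J}$ are deterministic matrices, $J$ is fixed, and all dimensions are polynomial in $n$. A *flattening* is the matrix obtained from the coefficients by appending each index $e_j$ either to the row index or to the column index. Then
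$$\mathbb E\|Y\|\lessapprox\text{the largest norm of a flattening}. \tag{5.4}$$

*Proof of Lemma 4.* In this proof $g_i$ denotes the $i$th row of $\Gamma$. Put $t_i=g_i\cdot u$ and $S=\sum w_it_i^2$. We must bound $\widetilde ES$ for all $\widetilde E$ simultaneously.

For (a), let $T=\max_{i\ne j}|g_i\cdot g_j|$. Cauchy–Schwarz and $\pm2w_iw_jt_it_j\le_sw_iw_j(t_i^2+t_j^2)$ give
$$(\widetilde ES)^2\le\widetilde E\Big\|\sum_i w_it_ig_i\Big\|^2\le\big(\max_i\|g_i\|^2+mT\big)\widetilde ES .$$
Since $\mathbb E\max_i\|g_i\|^2\lessapprox d$ and $\mathbb ET\lessapprox\sqrt d$, the result follows.

We prove (b) in five steps.

1) *Passing to a Hermite polynomial.* Let $L=(\mathcal B/m)^{1/2k}\ge1$. Take $\iota\in\{0,1\}$ with $k+\iota$ even, and put
$$a_i=w_i(t_i/L)^\iota,\qquad W=m+S/L^2,\qquad\Lambda=(\widetilde EW^p)^{1/p}\ge m .$$
Then $\sum a_i^2\le_sW$. By Lemma 5,
$$\widetilde ES\le L^2\Lambda,\qquad\widetilde E\Big(\sum a_i^2\Big)^j\le\Lambda^j\quad(j\le p). \tag{5.5}$$
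Let $H_k$ be the monic Hermite polynomial of degree $k$. For all real $s$ and all $L\ge1$ we have $s^2\le K+s^\iota L^{-k}H_k(Ls)$. Therefore $W\le_sKm+L^{-k}U$, where $U=\sum a_iH_k(t_i)$. It follows that
$$\Lambda^p\le K\big(m^p+L^{-kp}\,\widetilde EU^p\big). \tag{5.6}$$

2) *Decoupling.* Write $\Gamma=k^{-1/2}(\Gamma^{(1)}+\dots+\Gamma^{(k)})$ with independent standard Gaussian matrices. The generating function of the Hermite polynomials gives
$$U=k^{k/2}\,\mathbb E[V\mid\Gamma],\qquad V=\sum_ia_i\prod_{j=1}^k(g_i^{(j)}\cdot u).$$
The binary form $x^p-y^p-py^{p-1}(x-y)$ is nonnegative, so Jensen's inequality remains valid under $\widetilde E$. Thus $\widetilde EU^p\le K\,\mathbb E[\widetilde EV^p\mid\Gamma]$.

Let $k_1=\lfloor k/2\rfloor$ and $k_2=k-k_1$, and set
$$\phi_i=\bigotimes_{j\le k_1}g_i^{(j)},\qquad\psi_i=\bigotimes_{j>k_1}g_i^{(j)},\qquad Q_i=\begin{pmatrix}0&\phi_i\psi_i^\top\\ \psi_i\phi_i^\top&0\end{pmatrix},\qquad R=\sum_ia_iQ_i .$$
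Then $V=v^\top Rv$ for the unit vector $v=2^{-1/2}(u^{\otimes k_1},u^{\otimes k_2})$. By Lemma 5,
$$\widetilde EV^p=\tau\big((vv^\top R)^p\big)\le|R|_{2p}^{\,p}. \tag{5.7}$$

Give each $i$ an independent uniform color $\chi(i)\in\{1,\dots,2p\}$. Put $R_s=2p\sum_{\chi(i)=s}a_iQ_i$ and $D_s=R_s-R$. Expand $\prod_s(R+D_s)$, and use Lemma 5 and Young's inequality. This gives
$$|R|_{2p}^{2p}\le2\,|\tau(R_1\cdots R_{2p})|+K\sum_s\tau(D_s^{2p}). \tag{5.8}$$
We will average (5.8) over the colors. Below, $\Xi$ denotes a nonnegative random variable which does not depend on $\widetilde E$ and satisfies $\mathbb E\Xi\lessapprox1$. It may change from line to line.

The trace $\operatorname{tr}(Q_{i_1}\cdots Q_{i_{2p}})$ is a sum of two products. Each is indexed by a cycle with $2p$ positions, whose edges have multiplicities $k_1$ and $k_2$ alternately. Every position has degree $k$. Each of the $kp$ edges contributes one scalar product $g^{(j)}_{i_s}\cdot g^{(j)}_{i_{s+1}}$.

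3) *Distinct colors.* Let $\mathbf M$ have rows indexed by $(i_1,i_3,\dots)$, columns indexed by $(i_2,i_4,\dots)$, and entries
$$\operatorname{tr}(Q_{i_1}\cdots Q_{i_{2p}})\prod_s1_{\{\chi(i_s)=s\}}.$$
By (5.5), $|\tau(R_1\cdots R_{2p})|\le K\|\mathbf M\|\Lambda^p$.

Fix the colors and one of the two products. Expand each scalar product with a coordinate index $l_e\le d$. The $2kp$ families $(g^{(j)}_{i,l})_{\chi(i)=s,\,l\le d}$ are independent, and each occurs once. So (5.4) applies.

In a flattening, call an index $i_s$ or $l_e$ *one-sided* if it occurs only in the row index or only in the column index. Up to zero rows and columns, the flattening is a tensor product of identity matrices, one for each two-sided index, and of vectors of ones, one for each one-sided index. Its squared norm is therefore the product of the sizes of the ranges of the one-sided indices.

Suppose that $h$ of the $i_s$ are one-sided. An edge joining two such positions is two-sided, because the positions have opposite parity. Hence at most $k\min(p,2p-h)$ edges are one-sided, and the squared norm is at most
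$$n^hd^{\,k\min(p,2p-h)}\le\max(n^pd^{kp},n^{2p})\le\mathcal B^{2p}.$$
Thus the color average of $|\tau(R_1\cdots R_{2p})|$ is at most $\Xi(\Lambda\mathcal B)^p$.

4) *Repeated indices.* We have $D_s=\sum\xi_ia_iQ_i$, where the $\xi_i=2p1_{\{\chi(i)=s\}}-1$ are independent, bounded and centered. The color average of $\tau(D_s^{2p})$ therefore involves only tuples in which every index is repeated.

Consider a pattern with $j\le p$ distinct indices. At least $k_1(j-1)$ edges join different indices. Up to logarithmic factors, their scalar products are at most $\sqrt d$ in absolute value, and the others are at most $d$. This holds for the maxima over all indices, in every $L^a$. So the traces are at most $d^{kp-k_1(j-1)/2}$, up to the same kind of factor.

Put $\bar a=1$ if $k$ is even, and $\bar a=\max_i\|g_i\|/L$ if $k$ is odd. Then $a_i^2\le_s\bar a^2$. Hence $\pm\prod_s a_{i_s}\le_s\bar a^{2p-2j}\prod a_i^2$, the last product being over the $j$ distinct indices. By (5.5), the pattern contributes at most
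$$d^{k_1/2}\,(\bar a^2d^k)^{p-j}\,(\Lambda d^{k-k_1/2})^j, \tag{5.9}$$
times a random factor whose moments are all $\lessapprox1$.

Now use $n\ge d^{k-1}$, $m\ge\sqrt n$ and $\mathcal B\ge\sqrt n\,d^{k/2}$:

- Since $k_2\le k-1$, we have $d^{k-k_1/2}\le\mathcal B$.
- If $k$ is even, then $m\mathcal B\ge nd^{k/2}\ge d^k$.
- If $k$ is odd, then $k\ge3$. As $mL^2=m^{1-1/k}\mathcal B^{1/k}\ge\sqrt{nd}$, we get $mL^2\mathcal B\ge nd^{(k+1)/2}\ge d^{k+1}$.

In both cases $\bar a^2d^k\le m\mathcal B\max(1,\max_i\|g_i\|^2/d)$. Since $m\le\Lambda$, the sum of the contributions (5.9) is at most $\Xi\,d^k(\Lambda\mathcal B)^p$.

5) *Conclusion.* By (5.8), $|R|_{2p}^{2p}\le\Xi\,d^k(\Lambda\mathcal B)^p$. Insert this in (5.7) and (5.6), and recall that $L^{-2k}\mathcal B=m$. We get
$$\Lambda^p\le Km^p+K\big(d^k\,\mathbb E[\Xi\mid\Gamma]\big)^{1/2}(\Lambda m)^{p/2}.$$
Hence $\Lambda^p\le Km^p(1+d^k\,\mathbb E[\Xi\mid\Gamma])$ for every $\widetilde E$. By (5.5), $\mathbb EN_{m,q}(\Gamma)^{2p}\lessapprox d^k(mL^2)^p$, which proves (b). ∎

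### 5.3. Proof of Theorem 3.

For the $m$ of part (a), Theorem 1 and Lemma 4(a) give
$$\mathcal D(\widehat C_{m,6})\lessapprox\frac dn+e^{-\sqrt{\log n}}\sqrt{\frac dn}+n^{1/2-1/r+o(1)}.$$
We have $1/2-1/r<-(1-\delta)/2$ exactly when $r<r_c$. This proves (a). Together with (2.3), it also proves (b) for $r\le r_c$.

Let $r>r_c$. Take $k\in\{k_0,k_0+1\}$ with $k\ge2$ and $\lambda_k=\lambda$, and put $m=\lceil n^{r/2-r\lambda}\rceil$. Since $0<\lambda<\delta/4$ and $r(2-\delta)>2$, we have $\sqrt n\le m\le n^{r/2}$. By (5.1), $\mathcal B/m\asymp n^{2k\lambda}$. Therefore
$$\frac{m^{1-1/k}\mathcal B^{1/k}}n\asymp m^{1-2/r}\asymp n^{-(2-r)(1/2-\lambda)}=n^{-\gamma}.$$
Apply Theorem 1, Lemma 4(b) with an even $p>k/\eta$, and (2.3). ∎

## 6. Lower bounds under computational constraints.

### 6.1. Two classes of procedures.

An estimator has *order at most $D$* if
$$\widehat C=\sum_{|J|\le D}f_J\big((x_i)_{i\in J}\big),$$
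where the $f_J$ are matrix-valued functions, square integrable when $X$ is a Brownian motion, and otherwise arbitrary. Realized covariances with deterministic truncation, empirical characteristic functions and multipower variations have bounded order. A polynomial of degree $j$ in statistics of order $D$ has order at most $jD$. This is the samplewise degree of [5].

The second class formalizes estimating equations for i.i.d. increments. A *query procedure* [8] chooses functions $f:\mathbb R^d\to[0,1]$ one after another. For each it receives a number within
$$\sqrt{\mathbb Ef(x_1)/n}+1/n$$
of $\mathbb Ef(x_1)$, which is the accuracy of an empirical mean. Any such answer is called admissible. Each new function, and the final output, may depend arbitrarily on the previous answers.

Put
$$\gamma_L=\frac{(2-r)(3-2\delta)}{2(4-r)}=(2-r)\Big(\frac12-\lambda_2'\Big).$$
By (5.3), $\gamma_L<(1-\delta)/2$ exactly when $r>r_c$.

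**Theorem 4.** *Let $r>r_c$ and $\eta>0$. Let $(\mathcal T,\bar\gamma)$ be either $(\mathcal S,\gamma)$ or, if $r<1+2\delta$, $(\mathcal L,\gamma_L)$. There is $\kappa>0$ such that the following hold for large $n$.*

*a) Every estimator of order at most $n^\kappa$ satisfies $\mathcal R(\widehat C,\mathcal T)\ge n^{-\bar\gamma-\eta}$.*

*b) For every query procedure using at most $\exp(n^\kappa)$ functions, there are an $X\in\mathcal T$ with i.i.d. increments and admissible answers for which $\|\widehat C-C\|\ge n^{-\bar\gamma-\eta}$ with probability at least $1/2$.*

**Remark 3.** Over $\mathcal S$, this matches Theorem 3(b) for all $\delta$ and all $r>r_c$. Over $\mathcal L$, it shows that the gap is present throughout $r_c<r\le r_s$, with constant volatility.

### 6.2. Proof of Theorem 4.

Multiplying the processes below by a small constant, we may assume $A=5$. We call Case 1 the class $\mathcal S$, and Case 2 the class $\mathcal L$.

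1) *The parameters.* In Case 1 put $k=k_0+1$ and $\bar\lambda=\lambda$. In Case 2 put $k=2$ and $\bar\lambda=\lambda_2'$. In both cases $0<\bar\lambda<\delta/4$, and we may assume $\eta<\bar\lambda$. Set
$$L=n^{\bar\lambda-\eta},\qquad\varepsilon=\varepsilon(L),\qquad\theta=\varepsilon L^2=n^{-\bar\gamma-(2-r)\eta}.$$
The definitions of $\lambda_k$ and $\lambda'_k$ show that, for some $\eta_1>0$,
$$\varepsilon L^{2k-2}\to0,\qquad L^4/d\le n^{-\eta_1},\qquad nd^{-k}\varepsilon^2L^{4k}\le n^{-\eta_1}. \tag{6.1}$$
In Case 1 we also arrange that $nd^{-k}\le n^{-\eta_1}$, which is possible because $k\delta>1$.

2) *The processes.* Let $J$ be a compound Poisson process with intensity $n\varepsilon$ and symmetric jumps $\pm L/\sqrt n$. Its Lévy measure gives mass $1$ to $|x|^r$. Fix an integer $j_0$ with $\varepsilon^{j_0+1}\le n^{-2}$. Let $\Omega_0$ be the event that no sampling interval contains more than $j_0$ jumps, so that $\mathbb P(\Omega_0^c)\le1/n$.

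Given $\Omega_0$, the rescaled increments of $J$ are i.i.d. copies of $LY$. Here $Y$ is symmetric and integer-valued, $|Y|\le j_0$, and $\mathbb P(Y\ne0)\le\varepsilon$. Moreover $\theta':=L^2\mathbb EY^2\asymp\theta$.

Let $Z\sim N(0,1)$. We construct a symmetric $\xi$, independent of $Y$, such that $\xi+LY$ has the same moments as $Z$ up to order $2k-1$. In Case 2 take $\xi\sim N(0,1-\theta')$.

In Case 1, the conditions form a triangular system. It prescribes values $\mathbb E\xi^{2j}=\mathbb EZ^{2j}+O(\varepsilon L^{2j})$ for $1\le j<k$, and by (6.1) these tend to the Gaussian values. Take $\xi=f(Z)$, where
$$f(x)=x+\sum_{j=1}^{k-1}\alpha_jx^{2j-1}\varphi(x)$$
and $\varphi$ is a nonzero, even, nonnegative, smooth function with compact support. At $\alpha=0$, the Jacobian of $\alpha\mapsto(\mathbb E\xi^{2j}/2j)_{j<k}$ is the invertible Gram matrix $(\mathbb E[Z^{2i+2j-2}\varphi(Z)])_{i,j}$. The inverse function theorem gives a solution with $\alpha\to0$. In particular $1/2\le f'\le2$.

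In both cases, the law $\mu_0$ of $\xi$ is at most $K$ times $N(0,1)$, and $\mathbb E\xi^2=1-\theta'$.

Let $M$ be a continuous martingale, independent of $J$, whose rescaled increments are i.i.d. with law $\mu_0$. In Case 2 it is a Brownian motion with variance $1-\theta'$. In Case 1 we use Bass's embedding [3] on each sampling interval:
$$M_t-M_{(i-1)/n}=n^{-1/2}\,\mathbb E\big[f\big(\sqrt n(B_{i/n}-B_{(i-1)/n})\big)\mid B_s,\ s\le t\big],$$
with $B$ a Brownian motion. Its volatility is a conditional expectation of $f'$, so it lies in $[1/2,2]$.

For a unit vector $v$ and an independent standard Brownian motion $W$ in $\mathbb R^d$, define
$$X^v=(I-vv^\top)W+v\,(M+J).$$
Both $X^v$ and $W$ belong to $\mathcal T$. Let $\mathbb Q$ be the law of $W$, and let $\mathbb P_v'$ be the law of the model $X^v$ conditioned on $\Omega_0$. We have $C=I$ under $\mathbb Q$, whereas
$$\mathbb E'_v[v^\top Cv]=1-\theta'. \tag{6.2}$$
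Under $\mathbb P'_v$ the $x_i$ are i.i.d. Their density with respect to $N(0,I)$ is $p_v(x)=p(v\cdot x)$, where $p$ is the density of the law $\mu$ of $\xi+LY$ with respect to $N(0,1)$.

3) *A correlation bound.* Let $\widehat\mu_j$ be the integral of the $j$th orthonormal Hermite polynomial against $\mu$, and use the same notation for other measures. With $\rho=v\cdot v'$,
$$\Psi(\rho):=\mathbb E_{\mathbb Q}\big[(p_v(x_1)-1)(p_{v'}(x_1)-1)\big]=\sum_{j\ge2k,\ j\text{ even}}\widehat\mu_j^{\,2}\rho^j .$$
Write $\mu=\mathbb P(Y=0)\mu_0+\pi$. Then $\pi\le K\varepsilon\sum_{|s|\le j_0}N(sL,1)$.

For $0\le t\le1$, the sum $\sum_j\widehat\pi_j^{\,2}t^j$ equals $\mathbb E[\pi'(Z)\pi'(Z')]$. Here $\pi'$ is the density of $\pi$ with respect to $N(0,1)$, and $Z,Z'$ are standard normal with correlation $t$. This expression is monotone in $\pi$. Its bilinear version for $N(a,1)$ and $N(b,1)$ equals $e^{abt}$. So the sum is at most $K\varepsilon^2e^{j_0^2L^2t}$. Comparing with $t=L^{-2}$ when $|\rho|\le L^{-2}$, we deduce that for all $\rho$,
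$$\sum_{j\ge2k}\widehat\pi_j^{\,2}|\rho|^j\le K\varepsilon^2(L^2\rho)^{2k}e^{j_0^2L^2|\rho|}.$$

In Case 1, the corresponding tail for $\mu_0$ is at most $K\rho^{2k}$. In Case 2 the full series for $\mu_0$ is $(1-\theta'^2\rho^2)^{-1/2}$, so its tail is at most $K\theta^4\rho^4\le K\varepsilon^2L^8\rho^4$. By (6.1), in both cases,
$$0\le n\Psi(\rho)\le Kn^{-\eta_1}(\sqrt d\,\rho)^{2k}e^{j_0^2L^2|\rho|}.$$

Now take $v,v'$ independent and uniform on the sphere. The even moments of $\sqrt d\,\rho$ are at most those of $Z$. For $1\le j\le n^{\eta_1/2k}$ we have $jL^2/\sqrt d\le1$ and $j^k\le n^{\eta_1/2}$. Cauchy–Schwarz then gives
$$\mathbb E\big[(1+d\rho^2)(n\Psi(\rho))^j\big]\le(Kn^{-\eta_1}j^k)^j\le(Kn^{-\eta_1/2})^j. \tag{6.3}$$
We take $\kappa=\eta_1/3k$.

4) *Proof of (a).* Let $\widehat C$ have order at most $D\le n^\kappa$. Put $\Delta=\widehat C-I$ and $\mathcal R=\mathcal R(\widehat C,\mathcal T)$. Expand the likelihood ratio as
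$$\prod_ip_v(x_i)=\sum_J\prod_{i\in J}(p_v(x_i)-1).$$
Under $\mathbb Q$, the terms with $|J|>D$ are orthogonal to the entries of $\Delta$. Average over $v$, and apply Cauchy–Schwarz for the Frobenius scalar product. By (6.3),
$$\big|\mathbb E\,\mathbb E_v'[v^\top\Delta v]\big|^2\le\mathbb E_{\mathbb Q}\|\Delta\|_F^2\ \mathbb E\Big[\rho^2\sum_{j\le D}\binom nj\Psi(\rho)^j\Big]\le d\,\mathcal R^2\cdot\frac Kd .$$
On the other hand, (6.2) gives
$$\big|\mathbb E'_v[v^\top\Delta v]+\theta'\big|\le\mathbb E_v'\|\widehat C-C\|\le2\mathcal R .$$
Thus $\theta'\le K\mathcal R$. Since $2-r<1$, this proves (a).

5) *Proof of (b).* Answer each query $f$ by $e_0=\mathbb E_{\mathbb Q}f(x_1)$. This is admissible for $W$, and it fixes the sequence of queries and the output.

Put $a(v)=\mathbb E'_vf(x_1)-e_0$. For even $j$, Cauchy–Schwarz in $L^2(N(0,I)^{\otimes j})$ gives
$$\mathbb E\,a(v)^j\le e_0^{j/2}\,\big(\mathbb E\Psi(\rho)^j\big)^{1/2}.$$
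Choose an even $j\in[2n^\kappa,n^{\eta_1/2k}]$. By (6.3) and Markov's inequality, $|a(v)|>\frac12\sqrt{e_0/n}$ has probability at most $e^{-j}$. Hence there is one $v$ with $|a(v)|\le\frac12\sqrt{e_0/n}$ for all the queries.

Let $e_v$ be the unconditional mean of $f(x_1)$ for $X^v$. Removing the conditioning changes the mean by at most $n^{-2}$, so $|e_v-e_0|\le\frac12\sqrt{e_0/n}+n^{-2}$. This implies $|e_v-e_0|\le\sqrt{e_v/n}+1/n$. The same answers are therefore admissible for $X^v$.

For that process, $v^\top Cv$ is an average of $n$ bounded i.i.d. variables with mean $1-\theta'$. Also $\theta'\sqrt n\to\infty$, because $\theta\ge n^{r/2-1}$ and $r>1$. So the common output has error at least $\theta'/3$, with probability tending to $1$, for one of the processes $W$ and $X^v$. ∎

## 7. Example: Dimension at least $\sqrt n$.

Let $\delta\ge1/2$. Then (5.2) and (5.3) give $\gamma=\min\{(1-\delta)/2,\gamma_L\}$, and the condition $r<1+2\delta$ always holds. The results for Lévy processes and for general semimartingales coincide. Up to arbitrarily small powers of $n$, the minimax error and the polynomial-time error are respectively
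$$\sqrt{\frac dn}\ \vee\ n^{-(1-r/2)}\qquad\text{and}\qquad\sqrt{\frac dn}\ \vee\ \Big(\frac d{n^{3/2}}\Big)^{\frac{2-r}{4-r}}.$$

For instance, take $d\approx n^{2/3}$, so that the jump-free error is $n^{-1/6}$. It is attained in polynomial time for $r<3/2$, and with unrestricted computation for $r<5/3$. At $r=8/5$ the minimax error is still $n^{-1/6}$, whereas the exponent in Theorems 3 and 4 is $5/36$.

## 8. Conclusions.

In dimension $n^\delta$, jumps of infinite variation have no first-order effect on the estimation of the volatility matrix as long as $r<1+\delta$. Removing them is feasible in polynomial time for $r<2/(2-\delta)$. Above this value, the two classes of procedures of Section 6 lose a power of $n$, which we have determined exactly over $\mathcal S$.

Two questions remain. For Lévy processes with $\delta<1/2$ and $r>r_c$, our polynomial-time upper and lower exponents need not coincide. It would also be useful to extend the results to a full set of idiosyncratic jumps, which (2.1) excludes.
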